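\documentclass{article}
\usepackage{amsmath,amssymb}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\D{\mathbb D}
\def\boK{\mathcal K}
\def\boM{\mathcal M}
\def\boT{\mathcal T}
\def\boV{\mathcal V}
\def\xx{\mathbf x}
\def\eps{\varepsilon}
\def\tO{\widetilde O}
\def\Fin{F^{\rm in}}
\def\Gin{G^{\rm in}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\res{\operatorname{res}}
\def\arccosh{\operatorname{arccosh}}
\def\cqfd{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem{convention}{Convention}
\begin{document}
\title{A minimal lamination of $\R^3$ with a non-proper leaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract: we construct a complete embedded minimal surface in an open half-space which has locally bounded curvature and accumulates smoothly on the boundary plane. So a minimal lamination of $\R^3$ with more than one leaf need not consist of planes.}

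\section{Introduction}

Minimal laminations of $\R^3$ arise as limits of embedded minimal surfaces with local curvature bounds, so they appear in many blow-up arguments. Two kinds are obvious: a single properly embedded minimal surface, and a closed set of parallel planes.

\medskip

In their proof of the uniqueness of the helicoid, Meeks and Rosenberg \cite{MR} showed that any other example must have a leaf which lies in an open half-space or slab and accumulates on its boundary. Such a leaf has unbounded curvature \cite{MR} and infinite genus \cite{MPR1}. It remains as an alternative in later structure theorems \cite{MPR2}, and to our knowledge it has been neither constructed nor ruled out. This leaves the following problem.

\medskip

{\em Does $\R^3$ have a minimal lamination other than the obvious ones? Equivalently, can a connected, complete, embedded minimal surface whose curvature is bounded in each ball fail to be proper?}

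\medskip

We prove that the answer is yes. Our lamination has two leaves: a horizontal plane, and a surface which is properly embedded in the open half-space above it. The curvature of this surface grows at most like a power of $\log|x|$. The precise statement is theorem \ref{main}.

\medskip

The example comes from a mechanical picture. Think of $\log r$ as time, and of a nearly flat sheet $x_3=v\log r+h$ as a particle with velocity $v$. A ring of many small catenoidal necks between two sheets then acts as an almost elastic collision. The lower half of a catenoid is a falling particle, and we want to keep it, and everything it hits, above a fixed plane forever.

A collision between two single sheets does not help, since it merely passes the velocity on. Instead we let a stack of close sheets fall on a stack at rest which has twice as many. We put a ring of necks in every gap, all at about the same radius. The first stack bounces back with one third of its speed and leaves. The second one falls with two thirds of that speed, until it meets the next stack. If the $k$-th collision happens at a time of order $2^{k/2}$, the total fall is finite, while the necks go off to infinity.

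\medskip

To turn this picture into a surface we use the idea of Traizet's paper \cite{T2}: on a Riemann surface made of infinitely many spheres joined by necks, the principal parts of a differential at the necks are the fixed point of a contraction in a space of bounded sequences. We apply it to spinors, which makes the conformality equation automatic.

In previous applications of that idea \cite{MT,CT}, periods are closed by the implicit function theorem in $\ell^\infty$, which requires a uniformly non-degenerate configuration. Here both the number of rings in a collision and the number of necks in a ring tend to infinity. Our main estimate, lemma \ref{nondeg}, bounds the inverse of the linearised equations by a power of the logarithm of the radius. This is enough, because the errors are negative powers of the radius.

\medskip

The closest earlier construction is Traizet's embedded surface with unbounded curvature \cite{T3}. From it we take the use of rings with more and more necks at rapidly increasing radii. The forces between necks are those of \cite{T1}. A collision resembles a saddle tower of Karcher \cite{K} bent along a circle. Separating the rotationally invariant part of the problem from the rest is familiar from doubling constructions \cite{KM}, and for the spinor representation we refer to \cite{KS}.

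Complete minimal surfaces {\em immersed} in a slab were found by Jorge and Xavier \cite{JX}. Non-proper embedded hypersurfaces of $\R^{n+1}$, $n\geq3$, were recently found by Aryan and McWeeney \cite{AM}. In those dimensions the catenoid itself lies in a slab, whereas in $\R^3$ the half-space theorem \cite{HM} holds.

\section{Minimal laminations}

\begin{definition}
A minimal lamination of $\R^3$ is a closed set which is a disjoint union of connected, complete, injectively immersed minimal surfaces, called leaves, with curvature bounded on compact sets. It is required to be locally a product: each point has a neighborhood homeomorphic to $\mbox{disk}\times(0,1)$, in which the leaves appear as the slices over a closed subset of $(0,1)$.
\end{definition}

Here is what was known. We will not use it.

\begin{theorem}[Meeks, Rosenberg \cite{MR}; Meeks, P\'erez, Ros \cite{MPR1}]
A minimal lamination of $\R^3$ with more than one leaf consists of a non-empty closed set of parallel planes and a possibly empty set of non-flat leaves. Each non-flat leaf is properly embedded in an open slab or half-space bounded by these planes, and has unbounded curvature and infinite genus.
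\end{theorem}

We prove that non-flat leaves do occur.

\begin{theorem}
\label{main}
There is a connected, complete, embedded minimal surface $\boM\subset\R^3$ without boundary such that:
\begin{enumerate}
\item $\boM$ is properly embedded in the open half-space $x_3>0$.
\item For each $R$, the part of $\boM$ in the cylinder $x_1^2+x_2^2\leq R^2$ is the union of a compact set and a sequence of disjoint graphs over the disk of radius $R$, which converge smoothly to $0$. Hence $\boM\cup\{x_3=0\}$ is a minimal lamination of $\R^3$ with two leaves.
\item $\boM$ has infinite genus and one limit end. Its other ends are catenoidal, with logarithmic growths $v_0>v_1>\cdots$ tending to $0$.
\item Its Gauss curvature satisfies $|K(x)|\leq C\log^{12}(2+|x|)$.
\end{enumerate}
\end{theorem}

Using a translated and a reflected copy of $\boM$, we obtain

\begin{corollary}
For any non-empty compact set $Z\subset\R$, the planes $x_3=h$, $h\in Z$, are the flat leaves of a minimal lamination of $\R^3$ which has two non-flat leaves.
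\end{corollary}

\begin{remark}\em
A connected, complete, embedded minimal surface is proper if it has bounded curvature \cite{MR}, or finite topology \cite{CM}, or finite genus and one limit end \cite{MPR3}. A complete minimal surface with bounded curvature in a half-space is flat \cite{X}. By theorem \ref{main}, bounded curvature cannot be relaxed to polylogarithmic growth in these statements, nor finite genus to finite genus in each ball. We do not settle whether a non-flat leaf can lie in a slab.
\end{remark}

\begin{remark}\em
The part of a non-proper leaf between a limit plane and a parallel plane is connected \cite{MR,MPR2}. This is sometimes summarised by saying that a parallel plane cuts the leaf into two components. That conclusion follows in a slab, but not in a half-space, where only one side has a limit plane. Indeed, by points 2 and 3, $\boM\cap\{x_3>h\}$ has infinitely many annular components for $h>0$.
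\end{remark}

\section{Rings of necks}

The construction depends on a number $A\geq1$ and two integers $\Lambda$ and $N$. Put
$$N_{-1}=1,\qquad N_k=2^kN,\qquad m_k=\Lambda N_k^2\qquad(k\geq0),$$
$$t_k=(2^kN)^{1/2},\qquad \eps_k=e^{-t_k}\qquad(k\in\Z).$$

\begin{convention}\em
$A$ is an absolute constant, fixed in section \ref{section-period}. Then $\Lambda$ is taken large depending on $A$, and finally $N$ large depending on $A$ and $\Lambda$. The constant implied in $O_0(\cdot)$ is absolute, the one in $O_A(\cdot)$ depends only on $A$, and the one in $O(\cdot)$ only on $A$ and $\Lambda$. The letters $C,c$ denote positive constants of this last kind. When an index $k$ is under discussion, $\tO(x)$ means $O(t_k^C\,x)$.
\end{convention}

We will constantly use two facts. First, $\eps_{k-1}=\eps_k^{1/\sqrt2}$, with $0.70<1/\sqrt2<0.71$. Second, for fixed $\delta'<\delta$ and $N$ large, a quantity which is $\tO(\eps_k^{\delta})$ is at most $\eps_k^{\delta'}$ for all $k\geq-1$.

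\subsection{Sheets and necks}

The {\em sheets} are copies of $\C$, numbered $n=0,1,2,\dots$ from the top down. A neck of {\em level} $n$ joins sheet $n$ to sheet $n+1$. Let $n_{-1}=0$ and $n_{k+1}=n_k+N_k$. For $k\geq 0$, {\em stack} $k$ consists of the sheets $n_{k-1}<n\leq n_k$. Stack $-1$ is sheet $0$.

There is one neck of level $0$, called the central neck. It forms {\em generation} $-1$. For $k\geq0$, generation $k$ has one {\em ring} of $m_k$ necks at each level $n$ with $n_{k-1}<n<n_{k+1}$. We call it ring $(k,n)$, and denote by $E_k$ the set of necks of generation $k$.

So the sheets of stack $k$ only meet generations $k-1$ and $k$, and each of them carries $\tO(1)$ necks. For $k\geq0$, level $n_k$ has one ring, and each level between $n_k$ and $n_{k+1}$ has two.

\subsection{Parameters}

For a sequence $(P_n)$ write $(\Delta P)_n=2P_n-P_{n-1}-P_{n+1}$. Generation $k\geq0$ has three groups of parameters. The first group describes the rings:
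$$\kappa_k\in[1,3],\qquad y_n^k\in[-A,A]\quad(n_k<n<n_{k+1}),$$
$$\theta^k_n\in[-1/N_k,1/N_k]\quad(n_{k-1}<n<n_{k+1}-1).$$
Let $M_{-1}=1$ and $M_k=\kappa_kM_{k-1}$. The {\em size} $P^k_n$ of ring $(k,n)$ is defined by $P^k_{n_k}=M_k$, by $P^k_n=0$ outside $n_{k-1}<n<n_{k+1}$, and by
\begin{equation}
\label{defP}
(\Delta P^k)_n=\frac{M_k}{m_k}\times
\begin{cases}5A&\mbox{if }n_{k-1}<n<n_k,\\ y^k_n&\mbox{if }n_k<n<n_{k+1}.\end{cases}
\end{equation}
We also set $P^{-1}_0=1$ and $P^{-1}_n=0$ for $n\neq0$. The {\em radius} $r^k_n$ of the ring is defined by
$$r^k_{n_k}=e^{t_k},\qquad \left(\frac{r^k_{n+1}}{r^k_n}\right)^{m_k}=\frac{1+\theta^k_n}{1-\theta^k_n}.$$
When $k$ is fixed we drop it from $P,r,\theta,y,M,m,t,\eps$, but never from $N_k$.

Let $T_n$ be the piecewise affine function with values $0,1,0$ at $n_{k-1},n_k,n_{k+1}$. The sequence $P-MT$ vanishes at these three points, and between them its second differences are at most $5AM/m$ in absolute value. Hence
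\begin{equation}
\label{slopes}
|(P_n-P_{n-1})-M(T_n-T_{n-1})|\leq\frac{5AM}{\Lambda N_k}\qquad(n_{k-1}<n\leq n_{k+1}).
\end{equation}
For $\Lambda\geq10A$ it follows that $P$ is monotone on each side of $n_k$, and we have
\begin{equation}
\label{tent}
\tfrac12MT_n\leq P_n\leq\min\{M,\tfrac32MT_n\},\qquad |\log r_n-t|\leq 3/m.
\end{equation}

To the necks $e$ of ring $(k,n)$ we assign the $m$ roots $p_e^0$ of
$$z^m=(-1)^nr_n^m,$$
so consecutive rings are staggered. The rotation by $\varpi=e^{2\pi i/m_0}$ and complex conjugation permute these roots, so they act on the necks. We call a family of complex numbers $(x_e)$ {\em symmetric} if $x_{\varpi e}=x_e$ and $x_{\bar e}=\overline{x_e}$.

Let $\boV_k$ be the real vector space of symmetric families $\xx=(\xi_e,\gamma_e)_{e\in E_k}$, with $\xi_e=\alpha_e+i\beta_e\in\C$ and $\gamma_e\in\R$, which have mean zero on each ring. Note that $\boV_0=0$. The second group of parameters is a vector $\xx_k\in\boV_k$ with $\|\xx_k\|_\infty\leq\eps_k^{1/5}$. The position and size of the neck $e$ are
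$$p_e=p_e^0\exp(\xi_e),\qquad \tau_e=\frac{P_n}{m}(1+\gamma_e).$$
The sizes of the necks of a ring add up to $P_n$ exactly.

The third group consists of numbers $q_e\in\C$ and $\sigma_e\in\R$ for $e\in E_k$, of modulus at most $\eps_k^{1/2}$, such that $(q_e/p_e^0)$ and $(i\sigma_e)$ are symmetric. For the central neck we fix $\tau_e=1$ and $p_e=q_e=\sigma_e=0$.

\medskip

The set $\boK$ of all parameters is a product of finite dimensional compact convex sets. We give it the product topology. All estimates below are uniform on $\boK$.

Since $1\leq M_k\leq3^{k+1}$, we have
\begin{equation}
\label{sizes}
c\,t_k^{-6}\leq\tau_e\leq\tfrac12\qquad(e\in E_k,\ k\geq0).
\end{equation}
Two necks of generation $k$ on the same sheet have arguments at least $1/m_k$ apart, and different generations have very different radii. So for $k\geq-1$,
\begin{equation}
\label{separation}
|p_e-p_{e'}|^{-1}=\tO(\eps_k)\quad\mbox{if $e\in E_k$ and $e'\neq e$ share a sheet.}
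\end{equation}

\section{Opening nodes}

A neck $e$ of level $n$ has two {\em sides}: $e^+$ in sheet $n$ and $e^-$ in sheet $n+1$. If $a$ is one side, $a'$ denotes the other. Put
$$p_{e^\pm}=p_e\pm q_e,\qquad s_{e^\pm}=\tfrac12(\pm\tau_e+i\sigma_e),$$
so $s_{a'}=-\overline{s_a}$ and $|s_a|\leq\frac12$. Remove all the disks $|z-p_a|\leq|s_a|/2$ from the sheets, and make the identifications
$$p_a+\zeta\ \sim\ p_{a'}+\zeta',\qquad \zeta'=\overline{s_a^2/\zeta},\qquad |s_a|/2<|\zeta|<2|s_a|.$$
This gives a connected Riemann surface $\Sigma$, with coordinate $z$ on even sheets and $\bar z$ on odd sheets. The circle $|\zeta|=|s_a|$ is the {\em waist} of the neck. The waists cut $\Sigma$ into closed pieces $S_n$, where $S_n$ is sheet $n$ minus the disks $|z-p_a|<|s_a|$.

\subsection{Spinors}

To a pair $\psi=(f,g)$ of holomorphic functions of $z$ without common zero, associate the closed 1-form with values in $\C\times\R=\R^3$
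$$\Phi=\big(f^2dz-\bar g^2d\bar z,\ 2\Re(fg\,dz)\big).$$
Its local primitives are conformal minimal immersions, with
\begin{equation}
\label{metric}
ds=(|f|^2+|g|^2)|dz|,\qquad K=-\frac{4|fg_z-gf_z|^2}{(|f|^2+|g|^2)^4}.
\end{equation}
Let $J(f,g)=(-\bar g,\bar f)$. For a holomorphic function $\varphi$ with values in $\C^2$, define the holomorphic function
$$(\Theta_a\varphi)(\zeta)=\frac{s_a}{\zeta}\,J\varphi\big(\overline{s_a^2/\zeta}\big).$$
From $s_{a'}=-\overline{s_a}$ we get $\Theta_a\Theta_{a'}=\mbox{id}$. From $d\overline{\zeta'}=-s_a^2\zeta^{-2}d\zeta$ we see that $\Phi$ is well defined on $\Sigma$ as soon as
\begin{equation}
\label{matching}
\psi(p_a+\cdot)=\Theta_a\big(\psi(p_{a'}+\cdot)\big)\quad\mbox{for all sides }a.
\end{equation}

Following \cite{T2}, we write $\psi$ on each sheet as a sum of principal parts, each of which is determined by the regular part on the other side of its neck:
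\begin{equation}
\label{psi}
\psi(z)=(1,0)+\sum_a(\Theta_au_{a'})(z-p_a).
\end{equation}
The sum is over the sides in the sheet. The unknown $u=(u_a)$ is a bounded family of continuous maps $u_a=(f_a,g_a)$ from the closed unit disk to $\C^2$, holomorphic inside. These families form a Banach space for the sup norm.

\begin{lemma}
\label{spinor}
There is a family $u$ for which \eqref{psi} satisfies \eqref{matching}. Each $u_a$ depends continuously on the point of $\boK$. If $a$ has generation $k$, then $u_a=(1,0)+\tO(\eps_k)$, so
\begin{equation}
\label{polar}
(\Theta_au_{a'})(\zeta)=\frac{s_a}{\zeta}\big((0,1)+\tO(\eps_k)\big)\qquad\mbox{for }|\zeta|\geq|s_a|/2.
\end{equation}
Moreover $\psi(\varpi z)=(f(z),\bar\varpi g(z))$ and $\psi(\bar z)=\overline{\psi(z)}$.
\end{lemma}
Proof. Define a real linear operator by
$$(\boT u)_a(\zeta)=\sum_{b\neq a}(\Theta_bu_{b'})(p_a+\zeta-p_b),$$
where $b$ runs over the other sides in the sheet of $a$. We have $|\Theta_bu_{b'}(\zeta)|\leq\|u\|/|\zeta|$. So by \eqref{separation},
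$$\|(\boT u)_a\|=\tO(\eps_k)\|u\|\leq\tfrac12\|u\|.$$
Hence $u=(1,0)+\boT u$ has a unique bounded solution, and it satisfies the stated estimate. For this solution $\psi(p_a+\cdot)=u_a+\Theta_au_{a'}$, which gives \eqref{matching} because $\Theta_a\Theta_{a'}=\mbox{id}$.

The series $u=\sum_\nu\boT^\nu(1,0)$ converges uniformly on $\boK$. The component $a$ of each term is a continuous function of finitely many parameters, so $u_a$ is continuous. Finally, the families $(f_{\varpi a}(\varpi\zeta),\varpi g_{\varpi a}(\varpi\zeta))$ and $\overline{u_{\bar a}(\bar\zeta)}$ solve the same equation as $u$, so they are equal to $u$.
\cqfd

By \eqref{polar}, $f=1+\tO(\eps_{k-1})$ on the sheets of stack $k$. In particular $\psi$ has no zero.

\subsection{Periods}

On a sheet, each of the functions $\varphi=f^2-1$, $g^2$, $2fg$ vanishes at infinity. It is therefore the sum of its principal parts:
$$\varphi=\sum_a\sum_{\nu\geq1}\varphi_{a,\nu}(z-p_a)^{-\nu}.$$
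Put $\res_a\varphi=\varphi_{a,1}$ and $I\varphi=\sum_a\sum_{\nu\geq2}\frac{\varphi_{a,\nu}}{1-\nu}(z-p_a)^{1-\nu}$. Let
$$B_a=\overline{\res_af^2}+\res_ag^2,\qquad R_a=\res_af^2-\overline{\res_ag^2},\qquad H_a=\res_a2fg.$$
Define $X_n:S_n\to\C\times\R$ by
\begin{align*}
X_n=\Big(&z+\sum_aR_a\log|z-p_a|+I(f^2-1)-\overline{I(g^2)},\\
&\sum_a\Re H_a\log|z-p_a|+\Re I(2fg)\Big).
\end{align*}
If all $B_a$ and $\Im H_a$ vanish, then $dX_n=\Phi$.

In terms of the Taylor coefficients $(f_{a,\nu},g_{a,\nu})$ of $u_a$ at $0$,
\begin{align}
\label{B}
B_a&=2\sum_{\nu\geq0}\big(s_a^{2\nu+1}g_{a,\nu}\overline{f_{a',\nu}}+s_{a'}^{2\nu+1}g_{a',\nu}\overline{f_{a,\nu}}\big),\\
\nonumber
H_a&=2\sum_{\nu\geq0}s_a^{2\nu+1}\big(f_{a,\nu}\overline{f_{a',\nu}}-g_{a,\nu}\overline{g_{a',\nu}}\big).
\end{align}
So $B_{a'}=B_a$ and $H_{a'}=-\overline{H_a}$. We write $B_e=B_{e^+}$ and $H_e=H_{e^+}$.

For a neck $e$ of level $n$, let $(W_e,\widehat G_e)\in\C\times\R$ be the mean of $X_n-X_{n+1}$ over the waist. The {\em period problem} asks for real numbers $h_n$ such that, for every $n$ and every neck $e$ of level $n$,
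\begin{equation}
\label{period}
\Im H_e=0,\qquad W_e=0,\qquad B_e=0,\qquad \widehat G_e=h_{n+1}-h_n.
\end{equation}
If this holds, the maps $X_n+(0,h_n)$ fit together to form a conformal minimal immersion $X:\Sigma\to\R^3$.

Put $\widehat F_e=2p_eB_e/\tau_e$. By lemma \ref{spinor}, all these quantities are continuous on $\boK$, and
$$B_{\varpi e}=\bar\varpi B_e,\quad W_{\varpi e}=\varpi W_e,\quad H_{\varpi e}=H_e,\quad \widehat G_{\varpi e}=\widehat G_e,$$
while replacing $e$ by $\bar e$ conjugates them. So $(\widehat F_e)$ and $(\widehat G_e)$ are symmetric, and the first three equations in \eqref{period} always hold for the central neck.

\medskip

Let $c_{ee'}$ be $2$ if $e$ and $e'$ have the same level, $-1$ if their levels differ by one, and $0$ otherwise. Define
$$F_e=\sum_{e'\neq e}c_{ee'}\tau_{e'}\frac{p_e}{p_e-p_{e'}},\qquad
G_e=2\tau_e\log\frac{\tau_e}2+\sum_{e'\neq e}c_{ee'}\tau_{e'}\log|p_e-p_{e'}|.$$

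\begin{lemma}
\label{expansion}
For $e\in E_k$, $k\geq0$,
$$\Im H_e=\sigma_e+\tO(\eps_k),\qquad W_e=2q_e+\tO(\eps_{k-1}),$$
$$\widehat F_e=F_e+O(\eps_k^{1/3}),\qquad \widehat G_e=G_e+O(\eps_k^{1/3}).$$
\end{lemma}
Proof. Let $a$ be a side of generation $k\geq-1$. On the circle $|\zeta|=|s_a|/2$ we have $\psi(p_a+\zeta)=(1,s_a/\zeta)+\tO(\eps_k)$. So the coefficients $\varphi_{a,\nu}$ of $f^2-1$, $g^2$, $2fg$ differ from those of $0$, $s_a^2/\zeta^2$, $2s_a/\zeta$ by $\tO(\eps_k)(|s_a|/2)^\nu$. This gives
\begin{equation}
\label{residues}
R_a=\tO(\eps_k),\qquad H_a=2s_a+\tO(\eps_k).
\end{equation}
It also gives, uniformly on $S_n$ for a sheet $n$ of stack $k$,
\begin{equation}
\label{Xn}
\begin{split}
X_n=\Big(&z+\sum_a\frac{\overline{s_a}^{\,2}}{\overline{z-p_a}}+\sum_aR_a\log|z-p_a|,\\
&\sum_a\Re H_a\log|z-p_a|\Big)+\tO(\eps_{k-1}).
\end{split}
\end{equation}
The two sheets of $e$ belong to stacks $k$ or $k+1$. Take means over the waist, where all logarithms are $O(t_k)$. Using \eqref{sizes}, \eqref{separation} and \eqref{residues}, we obtain $W_e=2q_e+\tO(\eps_{k-1})$ and $\widehat G_e=G_e+\tO(\eps_{k-1})$.

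By \eqref{B}, lemma \ref{spinor} and the equation for $u$, we have for $a=e^\pm$
$$B_e=2s_ag_a(0)+2s_{a'}g_{a'}(0)+\tO(\eps_k^2),\qquad
g_a(0)=\sum_{b\neq a}\frac{s_b}{p_a-p_b}+\tO(\eps_k\eps_{k-1}).$$
If $b$ is a side of $e'$, then $4s_as_b=\pm\tau_e\tau_{e'}+O(\eps_{k-1}^{1/2})$. The sign is $+$ exactly when $e'$ has the level of $e$, and in that case $e'$ occurs on both sheets. Since $|p_e|=O(1/\eps_k)$, we get $\widehat F_e=F_e+\tO(\eps_{k-1}^{1/2})$.
\cqfd

\section{Estimate of the forces}

Fix $k\geq0$, and let $e$ be a neck of ring $(k,n)$. Let $\Fin_e$ and $\Gin_e$ be defined like $F_e$ and $G_e$, with the sums restricted to $e'\in E_k$. For $e'\in E_{k\pm1}$, the ratio of the smaller to the larger of $|p_e|$ and $|p_{e'}|$ is $O(\eps^{0.29})$. So lemma \ref{expansion} gives
\begin{equation}
\label{split}
\begin{split}
\widehat F_e&=\Fin_e+(\Delta P^{k-1})_n+O(\eps^{1/4}),\\
\widehat G_e&=\Gin_e+(\Delta P^{k-1})_n\log|p_e|+G^+_n+O(\eps^{1/4}),
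\end{split}
\end{equation}
where $G_n^+=\sum_{e'\in E_{k+1}}c_{ee'}\tau_{e'}\log|p_{e'}|$ is the same for all necks of the ring. The first and second derivatives of $\Fin$ and $\Gin$ with respect to $\xx_k$ are $\tO(1)$, because $|p_e/(p_e-p_{e'})|=O(m)$.

\subsection{Means over the rings}

We write $\langle\cdot\rangle^k_n$ for the mean over ring $(k,n)$. The mean of a symmetric family is real.

\begin{lemma}
\label{means}
For $n_{k-1}<n<n_{k+1}$,
\begin{equation}
\label{meanF}
2P_n\langle\widehat F\rangle^k_n=P_nP_{n+1}\theta_n-P_{n-1}P_n\theta_{n-1}+Z_n,
\end{equation}
where a term with an undefined $\theta$ is zero and
$$Z_n=P_n\Big(2(\Delta P^{k-1})_n+(\Delta P^k)_n-\frac{2P_n}m+\tO(\eps^{1/5})\Big).$$
Moreover,
\begin{equation}
\label{meanG}
\langle\widehat G\rangle^k_n=(\Delta P^{k-1}+\Delta P^k)_n\,t_k+(\Delta P^{k+1})_n\,t_{k+1}+O_0(M_kt_k/m_k).
\end{equation}
\end{lemma}
Proof. Up to an error $\tO(\eps^{1/5})$ we may take $\xx_k=0$ in \eqref{split}. Then the sums of $p_e/(p_e-p_{e'})$ over the necks $e'\neq e$ of the rings $n$, $n+1$ and $n-1$ are respectively
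\begin{equation}
\label{ringsums}
\frac{m-1}2,\qquad \frac{m\,r_n^m}{r_n^m+r_{n+1}^m}=\frac m2(1-\theta_n),\qquad \frac m2(1+\theta_{n-1}).
\end{equation}
This gives \eqref{meanF}. In the same way,
$$\Gin_e=2P_n\log r_n+\frac{2P_n}m\log\frac{P_n}{2r_n}-\sum_{l=n\pm1}\frac{P_l}m\log(r_n^m+r_l^m).$$
By \eqref{tent} and $|\log P_n|\leq t$, this is $(\Delta P^k)_nt+O_0(Mt/m)$. The other two terms of \eqref{split} are evaluated by \eqref{tent}, using $M_{k\pm1}\leq3M_k$. For $N$ large, the errors which are powers of $\eps$ are less than $1/m$.
\cqfd

\subsection{Non-degeneracy}

Let $\Pi$ be the projection which subtracts from a family its mean on each ring.

\begin{lemma}
\label{nondeg}
Let $k\geq1$, and let $L_k$ be the differential at $0$ of the map
$$\xx\in\boV_k\ \mapsto\ \Pi\big(\Fin_e,\ \Gin_e-\alpha_e\Re\Fin_e\big)_{e\in E_k}\in\boV_k.$$
Then $L_k$ is invertible and $\|L_k^{-1}\|=\tO(1)$.
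\end{lemma}
Proof. We show that a quadratic form associated to $L_k$ is positive. In this proof $p_e$ and $\tau_e$ have their values at $\xx=0$. So $\tau_e=\tau_n:=P_n/m$ on ring $n$, and $\Fin_e$ is real.

\medskip

1) {\em The quadratic form.} Put
$$\omega_{ee'}=\frac{-p_ep_{e'}}{(p_e-p_{e'})^2}=\omega_{e'e},\qquad \chi_{ee'}=\frac{p_e}{p_e-p_{e'}}-\frac12=-\chi_{e'e}.$$
Since $\xx$ has mean zero on each ring, $\frac12\sum_{e'\neq e}c_{ee'}\tau_{e'}\gamma_{e'}=-\tau_e\gamma_e$, and similarly for $\alpha$. Differentiating, we find $L_k\xx=\Pi(\dot F,\dot G)$ with
\begin{align*}
\dot F_e&=\sum_{e'\neq e}c_{ee'}\tau_{e'}\big(\omega_{ee'}(\xi_e-\xi_{e'})+\chi_{ee'}\gamma_{e'}\big)-\tau_e\gamma_e,\\
\dot G_e&=\sum_{e'\neq e}c_{ee'}\tau_{e'}\big(\gamma_{e'}\log|p_e-p_{e'}|-\Re(\chi_{ee'}\xi_{e'})\big)\\
&\qquad-\tau_e\alpha_e+2\tau_e\gamma_e\Big(1+\log\frac{\tau_e}2\Big).
\end{align*}
We pair this with $\xx$. The terms which couple $\beta$ and $\gamma$ cancel, by antisymmetry of $\chi$. We obtain
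\begin{equation}
\label{form}
-\sum_e\tau_e\big(\Re(\overline{\xi_e}\dot F_e)+\gamma_e\dot G_e\big)=Q_1(\alpha)+Q_1(\beta)+Q_2(\gamma)+Q_3(\alpha,\gamma),
\end{equation}
where, with sums over ordered pairs,
\begin{align*}
Q_1(\alpha)&=-\frac12\sum_{e\neq e'}c_{ee'}\tau_e\tau_{e'}(\alpha_e-\alpha_{e'})^2\Re\omega_{ee'},\\
Q_2(\gamma)&=-\sum_{e\neq e'}c_{ee'}\tau_e\tau_{e'}\gamma_e\gamma_{e'}\log|p_e-p_{e'}|-2\sum_e\tau_e^2\gamma_e^2\Big(1+\log\frac{\tau_e}2\Big),\\
Q_3(\alpha,\gamma)&=-2\sum_{e\neq e'}c_{ee'}\tau_e\tau_{e'}\alpha_e\gamma_{e'}\Re\chi_{ee'}+2\sum_e\tau_e^2\alpha_e\gamma_e.
\end{align*}
The left side of \eqref{form} does not change if we apply $\Pi$ to $(\dot F,\dot G)$.

\medskip

2) {\em Fourier modes.} Let $\phi_e=\arg p_e$. On ring $n$ write
$$\alpha_e=\sum_jx_n(j)e^{ij\phi_e},\qquad\tau_e\gamma_e=\sum_j\mu_n(j)e^{ij\phi_e},\qquad-\frac m2<j\leq\frac m2.$$
By definition of $\boV_k$, only non-zero multiples of $m_0$ occur. Hence
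\begin{equation}
\label{lambda}
\lambda:=\frac{2|j|}m\quad\mbox{satisfies}\quad \frac{2N^2}{N_k^2}\leq\lambda\leq1.
\end{equation}
All the kernels above depend only on the two rings and on $\phi=\phi_{e'}-\phi_e$, and they are even in $\phi$. So different modes do not interact.

Fix $j$. Extend all sequences by zero and put $\eta_n=\tau_nx_n$. Let $\|\cdot\|$ be the $\ell^2$ norm in $n$, and $\nabla$ the first difference. Define
$$Y=\|\eta\|^2,\qquad D=\sum_n\tau_n\tau_{n+1}|x_{n+1}-x_n|^2,\qquad V=\sum_n\tau_n(\Delta\tau)_n|x_n|^2.$$
Expanding the squares gives $\|\nabla\eta\|^2=D+V$. We claim that
\begin{equation}
\label{V}
|V|\leq CY/N_k\qquad\mbox{and}\qquad|V|\leq C(D+Y/N_k^2).
\end{equation}
Let $\tau_*=M/m$. By \eqref{defP}, \eqref{slopes} and \eqref{tent},
$$|(\Delta\tau)_n|\leq C\tau_n/N_k,\qquad\sum_n|(\Delta\tau)_n|\leq C\tau_*/N_k,$$
where $n$ runs over the rings. The first bound gives the first inequality in \eqref{V}.

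For the second one, note that at least $N_k/2$ indices $l$ have $T_l\geq\frac12$. One of them satisfies $\tau_*^2|x_l|^2\leq CY/N_k$. Since $1/(T_\nu T_{\nu+1})\leq N_k|1/T_{\nu+1}-1/T_\nu|$, the sum of $1/(\tau_\nu\tau_{\nu+1})$ between $l$ and $n$ is at most $CN_k/(\tau_*\tau_n)$. By the Cauchy--Schwarz inequality,
$$\tau_*\tau_n|x_n|^2\leq C(Y/N_k+N_kD).$$
Multiplying by $|(\Delta\tau)_n|/\tau_*$ and summing proves \eqref{V}.

We will compare everything with the quantities
$$\mathcal A_j=D+\lambda^2Y,\qquad\mathcal B_j=\lambda^{-1}\|\nabla\mu\|^2+t\|\mu\|^2.$$

\medskip

3) {\em The form $Q_1$.} Let $\omega^0=1/(4\sin^2(\phi/2))$. Within a ring, $\omega=\omega^0$. For adjacent rings, $d=\log|p_{e'}/p_e|$ is $O(1/(mN_k))$, and $\phi$ is at least $\pi/m$ away from $2\pi\Z$. Therefore
\begin{equation}
\label{omega}
\Re\omega=\omega^0\Re\Big[\Big(\cosh\frac d2-i\sinh\frac d2\cot\frac\phi2\Big)^{-2}\Big]=\omega^0\big(1+O(N_k^{-2})\big).
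\end{equation}
Parseval's identity for the indicator function of $j$ consecutive residues modulo $m$ gives
$$\sum_{l=1}^{m-1}\frac{\sin^2(\pi jl/m)}{\sin^2(\pi l/m)}=j(m-j)\qquad(0\leq j\leq m).$$
So the sum of $\omega^0(1-\cos j\phi)$ over the other necks of the same ring is $m^2\lambda(2-\lambda)/8$. Subtracting the identity for $m$ from the one for $2m$, the sum over an adjacent ring is $m^2\lambda/4$. The case $j=m$ of this subtraction shows that the sum of $\omega^0$ over an adjacent ring is $m^2/4$.

Hence, if $\omega$ is replaced by $\omega^0$, mode $j$ contributes to $Q_1(\alpha)$ the amount
$$\frac{m^3}4\Big(\big[(1-\lambda)D+\lambda(2Y-V)\big]-\lambda(2-\lambda)Y\Big)=\frac{m^3}4\big((1-\lambda)D+\lambda^2Y-\lambda V\big).$$
The square bracket is the contribution of adjacent rings. Since $D\leq4Y+|V|\leq5Y$, we have $(1-\lambda)D+\lambda^2Y\geq c\mathcal A_j$.

Next, $\lambda|V|\leq CN^{-1/2}\mathcal A_j$. For $\lambda\geq N^{-1/2}$ this follows from the first inequality in \eqref{V}. For $\lambda\leq N^{-1/2}$ it follows from the second one and \eqref{lambda}.

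Finally, the terms coming from adjacent rings are all non-negative. So by \eqref{omega} and \eqref{lambda}, the error made in replacing $\omega$ by $\omega^0$ is at most
$$Cm^3N_k^{-2}\sum_j(D+\lambda Y)\leq Cm^3N^{-2}\sum_j\mathcal A_j.$$
For $N$ large we conclude that
\begin{equation}
\label{Q1}
Q_1(\alpha)\geq c\,m^3\sum_j\mathcal A_j.
\end{equation}
The same argument applies to $\beta$.

\medskip

4) {\em The form $Q_2$.} For $e$ in ring $n$ and $|l-n|\leq1$, we claim that
\begin{equation}
\label{log}
-\sum_{e'\neq e\mbox{\scriptsize\ in ring }l}e^{ij\phi}\log|p_e-p_{e'}|=\frac1\lambda+t\,\delta_{nl}+O(\log m).
\end{equation}
Write $-\log|p_e-p_{e'}|=-\log\max\{r_n,r_l\}+h(\phi)$. Here $h(\phi)=-\log|1-\varrho e^{i\phi}|$, with $\varrho\leq1$ and $\varrho=1-O(1/m)$. The constant term contributes $\delta_{nl}\log r_n$.

On $\pi/m\leq|\phi|\leq\pi$, the supremum of $|h|$ and the total variation of $h$ are $O(\log m)$. The integral of $|h|$ over $|\phi|\leq\pi/m$ is $O(m^{-1}\log m)$. Replace $h$ by its value at the midpoint on each arc of length $2\pi/m$ centered at a neck $e'\neq e$. This gives
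$$\frac{\pi\varrho^{|j|}}{|j|}=\int_{-\pi}^{\pi}h\,e^{ij\phi}d\phi=\frac{2\sin(\pi j/m)}{j}\sum_{e'\neq e}h(\phi)e^{ij\phi}+O(m^{-1}\log m).$$
Since $\varrho^{|j|}=1+O(\lambda)$ and $\pi/(2\sin(\pi\lambda/2))=1/\lambda+O(1)$, we obtain \eqref{log}.

As $|\log\tau_n|=O(\log m)$ and $\log m$ is much smaller than $t$,
\begin{equation}
\label{Q2}
Q_2(\gamma)=m\sum_j\Big(\lambda^{-1}\|\nabla\mu\|^2+(2t+O(\log m))\|\mu\|^2\Big)\geq m\sum_j\mathcal B_j.
\end{equation}

\medskip

5) {\em The form $Q_3$.} We have $\Re\chi_{ee'}=(|p_e|^2-|p_{e'}|^2)/(2|p_e-p_{e'}|^2)$. This vanishes within a ring. For $e$ in ring $n$ and $e'$ in ring $n+1$ it has constant sign, and its sum over $e'$ is $-m\theta_n/2$ by \eqref{ringsums}. So its Fourier multiplier is $m\vartheta_n/2$, where $\vartheta_n$ is real and $|\vartheta_n|\leq1/N_k$. By antisymmetry,
$$Q_3=m\sum_j\sum_n\Re\Big(m\vartheta_n(\overline{\eta_n}\mu_{n+1}-\overline{\eta_{n+1}}\mu_n)+2\overline{\eta_n}\mu_n\Big).$$
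Consequently
$$|Q_3|\leq m\sum_j\Big(\frac m{N_k}\|\eta\|\,\|\nabla\mu\|+\frac m{N_k}\|\nabla\eta\|\,\|\mu\|+2\|\eta\|\,\|\mu\|\Big).$$
We have $\|\eta\|^2\leq\lambda^{-2}\mathcal A_j$, $\|\nabla\mu\|^2\leq\lambda\mathcal B_j$ and $\|\mu\|^2\leq\mathcal B_j/t$. By \eqref{lambda} and \eqref{V}, $\|\nabla\eta\|^2\leq CN_k^2\mathcal A_j$. Using \eqref{lambda} again and $\lambda\geq2/m$, the three terms are at most $m(\mathcal A_j\mathcal B_j)^{1/2}$ times $N^{-1}$, $Ct^{-1/2}$ and $t^{-1/2}$ respectively. Since $t\geq N^{1/2}$, \eqref{Q1} and \eqref{Q2} give $|Q_3|\leq\frac12(Q_1(\alpha)+Q_2(\gamma))$ for $N$ large.

\medskip

As $m\lambda\geq2$, we have shown that \eqref{form} is at least $c\sum_e\tau_e^2(|\xi_e|^2+\gamma_e^2)$. The lemma follows from \eqref{sizes}, since $E_k$ has $\tO(1)$ elements.
\cqfd

\section{The period problem}
\label{section-period}

\begin{proposition}
\label{solution}
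There is a point of $\boK$ at which \eqref{period} has a solution, and at which
\begin{equation}
\label{kappa}
\kappa_0=\frac{2N}{N+1}+O_A\Big(\frac1{\Lambda N}\Big),\qquad\kappa_k=\frac43+O_A\Big(\frac1\Lambda\Big)\quad(k\geq1).
\end{equation}
\end{proposition}
Proof. We define a continuous map from $\boK$ to itself whose fixed points are solutions. The new value of each parameter is marked with a star.

\medskip

1) Let $q_e^*=q_e-W_e/2$ and $\sigma_e^*=\sigma_e-\Im H_e$. These have the required symmetries. By lemma \ref{expansion} they are $\tO(\eps_{k-1})$, hence of modulus at most $\eps_k^{1/2}$.

\medskip

2) For $k\geq1$ let
$$\xx_k^*=\xx_k-L_k^{-1}\Pi\big(\widehat F_e,\ \widehat G_e-\alpha_e\Re\widehat F_e\big)_{e\in E_k}.$$
The function $\log|p_e|-\alpha_e$ is constant on each ring. So by \eqref{split} we may replace $\widehat F,\widehat G$ by $\Fin,\Gin$ under $\Pi$, at the cost of an error $O(\eps_k^{1/4})$. The map in lemma \ref{nondeg} vanishes at $0$. By Taylor's formula and that lemma, $\xx_k^*=\tO(\eps_k^{2/5}+\eps_k^{1/4})$. Hence $\|\xx_k^*\|_\infty\leq\eps_k^{1/5}$.

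\medskip

3) For $n_k<n<n_{k+1}$ we have $(\Delta P^{k-1})_n=(\Delta P^{k+2})_n=0$. So \eqref{meanG} and \eqref{defP} give
$$\langle\widehat G\rangle^{k+1}_n-\langle\widehat G\rangle^k_n=\frac{M_k}{m_k}\,y^k_n\,(t_{k+1}-t_k)+O_0(M_kt_k/m_k).$$
Let
$$(y_n^k)^*=y_n^k-\frac{m_k}{M_k(t_{k+1}-t_k)}\Big(\langle\widehat G\rangle^{k+1}_n-\langle\widehat G\rangle^k_n\Big).$$
This is bounded by an absolute constant. We choose $A\geq1$ larger than that constant.

\medskip

4) Fix $k\geq0$, and regard \eqref{meanF} as the definition of $Z_n$. For a ring with $n\neq n_k$, \eqref{defP} gives $|(\Delta P^{k-1})_n|\leq4AM/m$. Hence
\begin{equation}
\label{Z}
|Z_n|\leq16A\,P_nM/m\qquad(n\neq n_k).
\end{equation}
At $n=n_k$, \eqref{slopes} gives, up to errors $O_A(M/(\Lambda N_k))$,
$$(\Delta P^{k-1})_{n}=-\frac{M_{k-1}}{N_{k-1}},\qquad(\Delta P^k)_n=M_k\rho_k,\qquad\mbox{where }\rho_k=\frac1{N_{k-1}}+\frac1{N_k}.$$
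(The first equality is exact if $k=0$.) Therefore
$$\sum_nZ_n=M_kM_{k-1}\rho_k\Big(\kappa_k-\frac{2N_k}{N_{k-1}+N_k}\Big)+O_A\Big(\frac{M_k^2}{\Lambda N_k}\Big).$$
Let $\kappa_k^*=\kappa_k-(M_kM_{k-1}\rho_k)^{-1}\sum_nZ_n$. Then $\kappa^*_k$ satisfies \eqref{kappa}, so it lies in $[1,3]$ for $\Lambda$ large. Finally, let
$$\theta_n^*=\frac{-1}{P_nP_{n+1}}\sum_{l\leq n}Z_l\quad(n<n_k),\qquad
\theta_n^*=\frac{1}{P_nP_{n+1}}\sum_{l>n}Z_l\quad(n\geq n_k).$$
For $n<n_k$, the sum has modulus at most $16A(n-n_{k-1})P_nM/m$, by \eqref{Z} and the monotonicity of $P$. By \eqref{tent}, $P_{n+1}\geq M(n-n_{k-1})/(2N_k)$. So $|\theta_n^*|\leq32A/(\Lambda N_k)\leq1/N_k$. The case $n\geq n_k$ is the same, counting from the other end.

\medskip

By the Schauder--Tychonoff theorem, a continuous map from a non-empty compact convex subset of a locally convex space to itself has a fixed point. Consider a fixed point of our map.

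Step 1 gives $W_e=0$ and $\Im H_e=0$. Step 4 gives $\sum_nZ_n=0$ and $P_nP_{n+1}\theta_n=-\sum_{l\leq n}Z_l$ for all $n$. So $\widehat F$ has mean zero on each ring, by \eqref{meanF}. Step 2, or symmetry if $k=0$, then shows that $\widehat F=0$ and that $\widehat G$ is constant on each ring. By step 3, $\widehat G$ takes the same value on two rings of the same level. So we can define the numbers $h_n$ inductively.
\cqfd

\section{Proof of theorem \ref{main}}

Let $X=(w,x_3):\Sigma\to\C\times\R$ be the minimal immersion given by proposition \ref{solution}. We show in turn that its ends are correctly ordered, that it is injective, and that its sheets converge to a plane.

When dealing with a sheet $n$ of stack $k$, we call a quantity {\em negligible} if it is $O(\eps_k^\delta)$ for an absolute constant $\delta>0$. We write $\approx$ for equality up to a negligible quantity. By \eqref{sizes}, negligible quantities are much smaller than the sizes of all necks on this sheet and on the neighboring ones.

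\subsection{Growth of the ends}

On sheet $n$ we have $f\to1$ and $g=O(1/z)$ at infinity, and $x_3-v_n\log|z|$ stays bounded there, where
$$v_n=\sum_{e\mbox{\scriptsize\ of level }n}H_e-\sum_{e\mbox{\scriptsize\ of level }n-1}H_e.$$

\begin{claim}
\label{growth}
The sequence $v_n$ is strictly decreasing and tends to $0$.
\end{claim}
Proof. By \eqref{residues}, $v_0\approx1$, and for a sheet $n$ of stack $k\geq0$,
$$v_n\approx(P^{k-1}+P^k)_n-(P^{k-1}+P^k)_{n-1}.$$
If $n$ and $n+1$ are both in stack $k$, then \eqref{defP} gives
$$v_n-v_{n+1}\approx(\Delta P^{k-1}+\Delta P^k)_n\geq(5A-4A)M_k/m_k,$$
which is not negligible. For $n$ in stack $k\geq1$, \eqref{slopes} and \eqref{kappa} give
$$v_n=\frac{M_{k-1}}{N_{k-1}}\Big(\frac13+O_A(1/\Lambda)\Big).$$
From one such stack to the next, the first factor is multiplied by $\frac23+O_A(1/\Lambda)$. Finally, $v_1\approx\kappa_0-1$ lies between $1/2$ and $1-1/N$ by \eqref{kappa}, while $v_2=O(1/N)$.
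\cqfd

\subsection{Embeddedness}

Let $n$ be a sheet of stack $k$. By \eqref{separation}, its necks are at least $\eps_k^{-2/3}$ apart.

Since $B_a=0$ and $g^2=O(z^{-2})$, we have $\sum_aR_a=-2\sum_a\overline{\res_ag^2}=0$. So in the first component of \eqref{Xn} we may replace $\log|z-p_a|$ by $\log(|z-p_a|/(1+|z|))$, which is $O(t_k)$ on $S_n$. Hence, uniformly for $z\in S_n$, with $e$ the neck of this sheet nearest to $z$,
\begin{equation}
\label{shape}
w\approx z+\frac{\tau_e^2}{4\,\overline{(z-p_e)}},\qquad
x_3\approx h_n+\sum_{e'}\pm H_{e'}\log|z-p_{e'}|,
\end{equation}
\begin{equation}
\label{shapepsi}
\psi\approx\Big(1,\frac{\pm\tau_e}{2(z-p_e)}\Big).
\end{equation}
The sum is over the necks of the sheet. The sign is $+$ for level $n$ and $-$ for level $n-1$. In particular $|w-z|\leq1$ on $S_n$.

We compare $X(S_n)$ with the graph of a function defined on the whole plane:
$$U_n(w)=h_n+\sum_e\pm H_e\,\ell_e(w),\qquad
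\ell_e(w)=\log\frac{\tau_e}2+\arccosh\max\Big\{1,\frac{|w-p_e|}{\tau_e}\Big\}.$$
We have $\ell_e(p_e+\zeta+\tau_e^2/(4\bar\zeta))=\log|\zeta|$ for $|\zeta|\geq\tau_e/2$, and
$$|\ell_e(w)-\ell_e(w')|\leq(2|w-w'|/\tau_e)^{1/2}.$$
So $\ell_e(w(z))\approx\log|z-p_e|$ for the nearest neck. This also holds for the other necks, since they are far from $z$. By \eqref{shape},
\begin{equation}
\label{graph}
x_3\approx U_n(w)\qquad\mbox{on }S_n.
\end{equation}

Let $\underline\tau_n$ be the smallest size of a neck of level $n$, and let $\D(p,r)$ denote the disk with center $p$ and radius $r$.

\begin{claim}
\label{gap}
We have $U_n-U_{n+1}\geq\underline\tau_n$ outside the disks $\D(p_e,2\tau_e)$, $e$ of level $n$. Inside these disks, the negative part of $U_n-U_{n+1}$ is negligible.
\end{claim}
Proof. The function $\Gamma=U_n-U_{n+1}$ is a constant plus a combination of the functions $H_e\ell_e$, with coefficient $2$ for level $n$ and $-1$ for levels $n\pm1$.

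Let $d=\eps_k^{-1/3}$ and let $e$ have level $n$. On $\D(p_e,d)$, the sum of the terms coming from the other necks has negligible oscillation. The waist of $e$ belongs to both $S_n$ and $S_{n+1}$. So $\Gamma\approx0$ on its projection by \eqref{graph}, and there $|w-p_e|\approx\tau_e$. Hence
$$\Gamma\approx2\tau_e\arccosh\max\{1,|w-p_e|/\tau_e\}\qquad\mbox{on }\D(p_e,d).$$
This proves the claim in these disks.

Let $\Omega$ be the complement of their union. Define $\Gamma^0$ by replacing each $\ell_{e}$ in $\Gamma$ by $\ell_e^0=\log\max\{|w-p_e|,\tau_e/2\}$. We have $\ell_e\leq\ell^0_e$ everywhere, and $\ell_e\approx\ell_e^0$ outside $\D(p_e,d)$. So on $\Omega$, $\Gamma\geq\Gamma^0$ up to a negligible error. On $\partial\Omega$ we have $\Gamma^0\approx\Gamma$, so $\Gamma^0\geq2\underline\tau_n$ there.

The function $\Gamma^0$ is superharmonic in $\Omega$, and it tends to $+\infty$ at infinity because $v_n>v_{n+1}$. By the minimum principle, $\Gamma^0\geq2\underline\tau_n$ in $\Omega$.
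\cqfd

\begin{claim}
$X$ is injective.
\end{claim}
Proof. Let $C_e\subset\Sigma$ be the annulus made of the points with $|z-p_a|\leq12|s_a|$ on the two sides $a$ of $e$. By \eqref{shapepsi} and \eqref{matching}, $\psi\approx(1,\tau_e/(2\zeta))$ on all of $C_e$, in the coordinate $\zeta=z-p_{e^+}$ continued across the waist. This is the spinor of a catenoid.

So in the coordinate $\zeta/|s_a|$, the map $X/\tau_e$ is, up to a translation, as close as we wish in $C^1$ to a fixed embedding of a compact annulus. Hence $X$ is injective on $C_e$. Also, by \eqref{shape}, a point of either sheet of $e$ with $|w-p_e|\leq4\tau_e$ belongs to $C_e$.

Now assume that $X(z)=X(z')$, with $z\in S_n$, $z'\in S_{n'}$ and $n\leq n'$.

\medskip

Suppose $n'=n$. If one of the two points is in a disk $\D(p_e,3\tau_e)$ around a neck of this sheet, then both are in $C_e$, so they are equal. Otherwise they can be joined outside these disks by a path of length at most $\frac\pi2|z-z'|$. Along it $|dw-dz|\leq\frac14|dz|$ by \eqref{shapepsi}. This forces $z=z'$.

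\medskip

Suppose $n'=n+1$. By \eqref{graph} and claim \ref{gap}, $w(z)\in\D(p_e,2\tau_e)$ for some $e$ of level $n$. Both points are then in $C_e$, so they are the same point of $\Sigma$.

\medskip

Suppose $n'\geq n+2$. Given $w\in\C$, call a level bad if $w\in\D(p_e,2\tau_e)$ for a neck $e$ of that level, and good otherwise. By \eqref{separation}, two consecutive levels are never both bad. So in the sum $\sum_{l=n}^{n'-1}(U_l-U_{l+1})(w)$, each bad term has a good neighbor. By claim \ref{gap}, half of a good term exceeds the negative parts of its two neighbors. Therefore
\begin{equation}
\label{order}
U_n-U_{n'}\geq\tfrac12\min\{\underline\tau_n,\underline\tau_{n+1}\}\quad\mbox{on }\C,\qquad n'\geq n+2.
\end{equation}
This contradicts \eqref{graph}.
\cqfd

\subsection{The limit plane}

\begin{claim}
The sequence $U_n(0)$ has a finite limit.
\end{claim}
Proof. Let $k\geq1$ and $n_k\leq n<n_{k+1}$. By \eqref{tent} and \eqref{residues},
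$$U_n(0)-U_{n+1}(0)=h_n-h_{n+1}+\sum_{l=k-1}^{k+1}(\Delta P^l)_n\,t_l+O(M_k/m_k).$$
Since $h_{n+1}-h_n=\langle\widehat G\rangle^k_n$, equation \eqref{meanG} gives
$$U_n(0)-U_{n+1}(0)=-(\Delta P^{k-1})_n(t_k-t_{k-1})+O(M_kt_k/m_k).$$
The first term vanishes unless $n=n_k$, and then it is $O(M_kt_k/N_k)$. Hence
$$\sum_{n_k\leq n<n_{k+1}}|U_n(0)-U_{n+1}(0)|=O(M_kt_k/N_k)=O(2^{-k/2}M_k).$$
By \eqref{kappa}, $\kappa_k\leq1.4<\sqrt2$ for $k\geq1$ and $\Lambda$ large. So the sum over $k$ converges.
\cqfd

We translate $X$ vertically so that this limit is $0$, and let $\boM=X(\Sigma)$.

\medskip

Proof of points 1 and 2. Fix $R$. For $n$ large, $S_n$ contains the disk $|z|\leq R+2$. On this disk $X(z)\to(z,0)$ uniformly as $n\to\infty$, by \eqref{shape}. The convergence is smooth in the interior because $X$ is harmonic.

Since $|w-z|\leq1$, the part of $X(S_n)$ over the disk $|w|\leq R$ is compact for every $n$. For $n$ large it is a graph over that disk, and these graphs converge smoothly to $0$.

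In particular $U_{n'}(w)\to0$ for each $w$. Letting $n'\to\infty$ in \eqref{order} and using \eqref{graph}, we find that $x_3>0$ on each $S_n$. A compact subset of the open half-space meets only finitely many of the sets $X(S_n)$. So $X$ is a proper injective immersion into the open half-space, hence an embedding.

A path of finite length in $\Sigma$ stays in a set $\{|w|\leq R\}$. The components of this set are compact, so the path does not diverge. Hence $\boM$ is complete.

Near a point of the plane $x_3=0$, the closure of $\boM$ consists of the plane and a sequence of disjoint graphs converging smoothly to it. Interpolating linearly between consecutive graphs gives a product chart. So $\boM\cup\{x_3=0\}$ is a minimal lamination.

\medskip

Proof of point 3. Two sheets joined by $m_k$ necks contribute genus at least $m_k-1$, so the genus is infinite. Remove from $\Sigma$ the part $|z|\leq R$ of $S_0,\dots,S_n$, with $R$ large. What remains consists of $n+1$ punctured disks and one other component, which contains all the later sheets. So $\Sigma$ has one end for each sheet, and one limit end. By claim \ref{growth}, the end of sheet $n$ is catenoidal with growth $v_n>0$.

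\medskip

Proof of point 4. By \eqref{polar} and Cauchy's estimate, $|\psi_z|\leq C\sum_a|s_a|\,|z-p_a|^{-2}$ on $S_n$. Also $\frac12\leq|\psi|\leq2$ there. So by \eqref{metric} and \eqref{separation}, $|K|\leq C$ except within distance $1$ of a neck $e$ of some generation $k\geq0$. Near such a neck, $|K|\leq C\tau_e^{-2}\leq Ct_k^{12}$ by \eqref{sizes}, and $t_k\leq C\log(2+|w|)$. This completes the proof of theorem \ref{main}.
\cqfd

\end{document}
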